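\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ang}[1]{\langle #1\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Sharp and strong non-uniqueness for the Navier--Stokes equations below Lions' $L^4$ condition}
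\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every $q\ge4$, the spaces $L^p_tL^q_x$ in which the unforced three-dimensional Navier--Stokes equations are strongly non-unique. If $\frac2p+\frac2q>1$, every weak solution in $L^p_tL^q_x$ shares its initial datum with infinitely many others in the same space. If $\frac2p+\frac2q\le1$, weak--strong uniqueness is known to hold. In particular, a fluid at rest can start to move in $L^r_{t,x}$ for any $r<4$, and in $L^2_tH^s_x$ for any $s<1$. Hence the energy equality criteria of Lions and Shinbrot are sharp among weak solutions. The main new ingredient is a planar viscous flow without circulation whose lifetime exceeds every power of its Reynolds number.
\end{abstract}

\section{Introduction}
A viscous incompressible fluid on the torus $\TT^3=\R^3/\ZZ^3$ is described by the Navier--Stokes equations
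\begin{equation}\label{NS}
\partial_tu-\Delta u+\div(u\otimes u)+\nabla p=0,\qquad \div u=0,
\end{equation}
with mean-free initial data $u|_{t=0}=u_0$. Here $u$ is the velocity and $p$ the pressure. These are also the magneto-hydrodynamic (MHD) equations with zero magnetic field.

Leray \cite{Le} and Hopf \cite{Ho} constructed global solutions which obey the energy inequality. Such a solution is unique and regular if it belongs to $L^p_tL^q_x$ with $\frac2p+\frac3q\le1$. This is the Ladyzhenskaya--Prodi--Serrin criterion; see \cite{Se,ESS}. Less is needed for the energy equality. By the theorems of Lions \cite{Li} ($p=q=4$) and Shinbrot \cite{Sh}, it is enough that
\begin{equation}\label{LS}
u\in L^p_tL^q_x,\qquad \frac2p+\frac2q\le1,\qquad q\ge4.
\end{equation}
Both criteria make sense for the following larger class of solutions.

\begin{defn}
A divergence-free and mean-free field $u\in L^2((0,T)\times\TT^3)$ is a \emph{weak solution} of \eqref{NS} with datum $u_0\in L^2$ if
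\[
\int_0^T\!\!\int_{\TT^3}u\cdot(\partial_t\varphi+\Delta\varphi)+u\otimes u:\nabla\varphi\dd x\dd t=-\int_{\TT^3}u_0\cdot\varphi(0)\dd x
\]
for all divergence-free $\varphi\in C_c^\infty([0,T)\times\TT^3)$.
\end{defn}

The Ladyzhenskaya--Prodi--Serrin criterion still gives uniqueness in this class, with $C_tL^3_x$ at the endpoint \cite{FJR,FLT,CL}. Cheskidov and Luo \cite{CL} conjectured that it is sharp, and distinguished two forms of sharpness for a space $X$:
\begin{itemize}
\item \emph{weak non-uniqueness}: some datum has two weak solutions in $X$;
\item \emph{strong non-uniqueness}: no weak solution in $X$ is determined by its datum.
\end{itemize}
Weak non-uniqueness for $\frac2p+\frac3q>1$ follows from the computer-assisted construction by Hou, Wang and Yang \cite{HWY} of distinct Leray--Hopf solutions with one singular datum. See also \cite{HQSZ}, and \cite{ABC} for the forced equations. Strong non-uniqueness is a different matter. It applies to the zero solution, so it requires the creation of energy. This is impossible in part of the supercritical range, by a result due essentially to Galdi \cite{Ga} and Berselli--Chiodaroli \cite{BC}. A short proof is recalled in the Appendix.

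\begin{prop}\label{rigid}
A weak solution with smooth datum which satisfies \eqref{LS} obeys the energy equality. It coincides with the smooth solution as long as the latter exists.
\end{prop}

This leads to the following question.
\vskip2mm
\emph{Is \eqref{LS} the true threshold for strong non-uniqueness? In particular, is Lions' exponent $4$ optimal?}
\vskip2mm

Weak solutions which gain energy were first obtained by Buckmaster and Vicol \cite{BV}, in $C_tH^s_x$ for a small $s>0$, through an intermittent version of the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS}. Buckmaster, Colombo and Vicol \cite{BCV} made such solutions smooth outside a small set of times. Cheskidov and Luo reached $L^p_tL^\infty_x$ for $p<2$ in \cite{CL}, and $C_tL^q_x$ for $q<2$ in two dimensions in \cite{CL2}. Nie and Ye \cite{NY} proved strong non-uniqueness in $L^p_tL^\infty_x$, $p<2$, for the MHD equations; see also \cite{LZZ}. Their paper is the starting point of the present one. A second method, based on an inverse cascade, was introduced by Coiculescu and Palasek \cite{CP}. It gives instantaneous Type I blow-up from smooth data \cite{CDP} and non-uniqueness in $L^2_tL^q_x$, $q<\infty$ \cite{MNY}. These results approach the boundary of \eqref{LS} only at $(p,q)=(2,\infty)$. We know of no earlier unforced solution which gains energy and lies in $L^3_{t,x}$.

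We answer the question affirmatively.

\begin{thm}[Sharp and strong non-uniqueness]\label{t:main0}
Let $1\le p\le\infty$ and $3<q\le\infty$ satisfy $\frac2p+\frac2q>1$. For every weak solution in $L^p(0,T;L^q(\TT^3))$ there are infinitely many others in this space with the same datum. Consequently, for $q\ge4$, strong non-uniqueness holds in $L^p_tL^q_x$ if and only if $\frac2p+\frac2q>1$.
\end{thm}

It is a consequence of the following theorem.

\begin{thm}\label{t:main}
Let $T>0$, $0<\varepsilon<\frac14$, and let $u_0,u_1\in C^\infty(\TT^3)$ be divergence-free and mean-free. There is a weak solution $u$ of \eqref{NS} with datum $u_0$ such that:
\begin{itemize}
\item[(1)] $u\in L^p(0,T;L^q(\TT^3))$ for all $p,q\in[1,\infty]$ with $\frac2p+\frac2q\ge1+\varepsilon$;
\item[(2)] $u$ is smooth on $([0,T]\setminus\mathcal B)\times\TT^3$, where $\mathcal B\subset(0,T)$ is compact and has Hausdorff dimension at most $\varepsilon$;
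\item[(3)] $\|u(T)-u_1\|_{L^\infty}\le\varepsilon$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
Let $0\le s\le1$ and $1<r<\frac4{1+s}$. There is a nonzero weak solution with zero datum in $L^r_tH^{s,r}_x$. This includes $L^r_{t,x}$ for $r<4$, $L^2_tH^s_x$ for $s<1$, and $L^3_tH^{s,3}_x$ for $s<\frac13$.
\end{cor}

\begin{rem}
The three families end at Lions' space $L^4_{t,x}$, at Leray's dissipation space $L^2_tH^1_x$, and at the Onsager regularity for the energy equality \cite{CCFS}. The solutions violate the energy inequality, so we make no claim about the energy equality within the Leray--Hopf class. With zero magnetic field they also solve the MHD equations.
\end{rem}

We close the introduction with three questions which are not settled here.
\begin{itemize}
\item[(1)] For $3<q<4$, does strong non-uniqueness hold whenever $\frac1p+\frac3q>1$?
\item[(2)] Can the solutions of Corollary \ref{cor} also be taken in $L^\infty_tL^2_x$?
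\item[(3)] Does Theorem \ref{t:main0} hold for MHD solutions with nonzero magnetic field, or in two dimensions?
\end{itemize}

\section{Outline of the proof}
A planar flow without circulation, placed around a line in space, exerts along that line a tension equal to its energy. Using lines in six directions, we can thus imitate any small impulsive stress. Starting these flows, and keeping them close to their planar model, requires new impulsive stresses. These live at smaller scales near the lines, and we replace them in the same way.

Keeping a flow on course turns out to be cheap. Starting it has a large polynomial cost, which must be offset by the smallness of its initial size. We therefore need a planar flow which grows by a super-polynomial factor before it decays. It is constructed in Sections \ref{s:conf} and \ref{s:cluster}.

Families of disjoint tubes come from the Mikado flows of \cite{DaS}. Decaying tubes which feed a larger scale are used in \cite{CP,CDP}, where they follow the heat equation. The self-similar arrangement of the generations resembles Scheffer's construction for the Navier--Stokes inequality \cite{Sc}.

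We write $\ang a=1+|a|$ and $\div(a\otimes b)=\partial_j(a_jb)$. Constants in $\lesssim$ and $O(\cdot)$ are absolute unless indicated. Let $\PP$ be the Leray projector, and set
\[
\KK_t=e^{t\Delta}\PP\div,\qquad K_t(x)=(\sqrt t+|x|)^{-4}.
\]
The operator $\KK_t$ acts on periodic fields by convolution on $\R^3$. Its kernel satisfies the classical bound $|\partial_t^j\nabla^k\KK_t(x)|\lesssim_{j,k}(\sqrt t+|x|)^{-4-2j-k}$.

\subsection{Parameters and inductive procedure}
Fix $0<\varepsilon<\frac14$. All parameters depend on one large integer $m$:
\begin{equation}\label{param}
M=m^{C_0},\qquad\lambda=M^{30},\qquad\delta=e^{-m^{1/4}},\qquad t_*=e^{-m^{1/3}}.
\end{equation}
Thus $\delta$ is smaller than any fixed negative power of $\lambda$, and $t_*$ is smaller than any fixed power of $\delta$. The integer $C_0$ is given by the next proposition, which provides the building block.

\begin{prop}\label{p:profile}
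There is an absolute constant $C_0$ such that, for all large $m$, there are smooth functions $\mathsf u,\mathsf p,\mathsf w,\mathsf S$ on $[t_*,\infty)\times\R^2$ with the following properties. The pair $(\mathsf u,\mathsf p)$ solves the planar Navier--Stokes equations, $\mathsf S$ is a symmetric matrix with $\div\mathsf S=\mathsf u$, and
\begin{equation}\label{weq}
(\partial_t+\mathsf u\cdot\nabla-\Delta)\mathsf w=(1+t\partial_t+\tfrac12y\cdot\nabla)\mathsf p.
\end{equation}
Each $\mathsf f\in\{\sqrt t\,\mathsf u,\ t\mathsf p,\ \mathsf w,\ \mathsf S\}$ satisfies
\begin{equation}\label{profile}
|\partial_t^j\nabla^k\mathsf f(t,y)|\le Mt^{-j-k/2}\ang t^{-1}\ang{y/\sqrt t}^{-12},\qquad j+k\le2.
\end{equation}
Finally, $\int\mathsf u\otimes\mathsf u\dd y=\frac12\|\mathsf u\|_{L^2}^2\Id$ at each time, and $\mathcal E:=\frac12\int_{t_*}^\infty\|\mathsf u\|_{L^2}^2\dd t\ge M^{-1}$.
\end{prop}

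A \emph{kicked solution} is a right-continuous, piecewise smooth solution of \eqref{NS} with finitely many jumps in time, each of the form $\PP\div S_i$ with $S_i$ smooth. Its \emph{defect} is $\sum_i\|S_i\|_{L^1}$. The iteration trades one kick for kicks with a much smaller defect.

\begin{prop}\label{p:main}
Let $m$ be large in terms of $\varepsilon$. There are constants $C_m,C_{m,k}$ and sets $[-1,1]=\mathcal B_0\supset\mathcal B_1\supset\cdots$, where $\mathcal B_1\subset(0,\frac12)$ and $\mathcal B_k$ is a finite union of closed intervals $I$ with $\sum|I|^{\varepsilon/2}\le2^{1-k}$, such that the following holds for every $n\ge0$.

Let $v$ be a smooth solution of \eqref{NS} on $[-1,1]\times(\R/\ell\ZZ)^3$, $\ell\in\mathbb N$, with $|v|\le\lambda^{-1}$. Let $\Sigma$ be a nonempty union of unit lattice cubes, and $S$ a measurable symmetric matrix field with $|S|\le\delta\one_\Sigma$. Then there is a kicked solution $u$ on $[-1,1]$, equal to $v$ on $[-1,0]$, such that:
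\begin{itemize}
\item[(a)] $|e^{(t-1)\Delta}(u(1)-v(1))-\KK_tS|\le M^{-6}\delta\,K_t*\one_\Sigma$ for all $t\ge1$;
\item[(b)] $\|u-v\|_{L^p_tL^q_x}\le C_m|\Sigma|^{1/q}$ whenever $\frac2p+\frac2q\ge1+\varepsilon$;
\item[(c)] the defect of $u$ is at most $2^{-n}|\Sigma|$;
\item[(d)] for $k\le n$, at times outside $\mathcal B_k$ there are no kicks and $|u|\le C_{m,k}$.
\end{itemize}
\end{prop}

For $n=0$ we take $u=v$ on $[-1,1)$ and $u(1)=v(1)+\PP\div e^\Delta S$. The step from $n$ to $n+1$ occupies Sections \ref{s:tubes}--\ref{s:verify}.

\subsection{Concatenation}\label{ss:concat}
We shall twice apply Proposition \ref{p:main}, at a fixed level $n$, on consecutive intervals $I_j=[t_j,t_{j+1}]$ of length $2\varrho_j^2$, where $\varrho_j^{-1}\in\mathbb N$. Suppose that $u(t_j)$ is known. Let $\tilde u$ be the smooth solution on $[t_j,t_{j+1})$ with $\tilde u(t_j)=u(t_j)$. Choose a symmetric field $H$ on $I_j$, which may depend on $\tilde u$, and put $S_j=\int_{I_j}H\dd s$. Assume that
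\begin{equation}\label{admiss}
\varrho_j|\tilde u|\le\lambda^{-1}\ \text{ on }[t_j,t_{j+1}),\qquad|S_j|\le\delta\one_{\Sigma_j},
\end{equation}
where $\Sigma_j$ is a union of lattice cubes of side $\varrho_j$. Let $\bar t_j$ be the midpoint of $I_j$. We apply the proposition to $\varrho_j\tilde u(\bar t_j+\varrho_j^2t,\varrho_jx)$ and $S_j(\varrho_jx)$, and scale back. This defines $u$ on $I_j$, with defect at most $2^{-n}|\Sigma_j|$ and
\begin{equation}\label{child}
\|u-\tilde u\|_{L^p(I_j;L^q)}\le C_m\varrho_j^{2/p-1}|\Sigma_j|^{1/q}.
\end{equation}
After the last interval we continue $u=\tilde u$ as a smooth solution.

The auxiliary field $\tilde u$ jumps at the times $t_{j+1}$. Hence
\begin{equation}\label{duh}
\tilde u(t)=e^{(t-t_0)\Delta}u(t_0)-\int_{t_0}^t\KK_{t-s}(\tilde u\otimes\tilde u)\dd s+\mathcal J(t),
\end{equation}
where $\mathcal J(t)$ is the sum of the heat evolutions of the jumps with $t_{j+1}\le t$. By (a), the $j$th term differs from $\KK_{t-\bar t_j}S_j$ by at most $M^{-6}\delta K_{t-\bar t_j}*\one_{\Sigma_j}$. For $s\in I_j$ put $\tau(s)=|I_j|$ and $D(s)=\delta|I_j|^{-1}\one_{\Sigma_j}$. If $t\ge t_{j+1}$, then $t-\bar t_j\ge\frac12(t-s)$, so the kernels satisfy
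\[
K_{t-\bar t_j}\lesssim K_{t-s},\qquad|\KK_{t-\bar t_j}-\KK_{t-s}|\lesssim\min\{1,\tfrac{\tau}{t-s}\}K_{t-s}.
\]
On the interval which contains $t$ we have $t-s\le\tau$. Therefore
\begin{align}
|\mathcal J(t)|&\lesssim\int_{t_0}^tK_{t-s}*D\dd s,\label{J1}\\
\Big|\mathcal J(t)-\int_{t_0}^t\KK_{t-s}H\dd s\Big|&\lesssim\int_{t_0}^tK_{t-s}*\Big[\Big(\frac{\tau}{t-s}\Big)^{1/4}|H|+M^{-6}D\Big]\dd s.\label{J2}
\end{align}

\subsection{Proof of Theorem \ref{t:main}}
Let $\bar u=(1-t/T)u_0+(t/T)u_1$. Since $\bar u$ is mean-free, $\partial_t\bar u-\Delta\bar u+\div(\bar u\otimes\bar u)=\div H$ for a smooth symmetric $H$. Put $A=1+\|H\|_{L^\infty}$, and let $\varrho$ be the largest power of $2$ with $2A\varrho^2\le\delta$. Run the above procedure from $u(0)=u_0$, with $\varrho_j=\varrho$ and $\Sigma_j=\TT^3$. On a final incomplete interval take $u=\tilde u$.

By \eqref{duh}, \eqref{J2} and the singular Gr\"onwall inequality,
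\[
\|\tilde u-\bar u\|_{L^\infty}\le C(\bar u,T)(\varrho^{1/2}+M^{-6})
\]
as long as the left side is at most $1$. For large $m$, it follows that \eqref{admiss} holds on every interval and that $\|\tilde u-\bar u\|_{L^\infty}\le\varepsilon$ on $[0,T]$.

Fix such an $m$, and let $u^n$ be the kicked solution obtained at level $n$. By \eqref{child}, the sequence is bounded in all the spaces in (1), and in particular in $L^3_{t,x}$. In Duhamel's formula for $u^n$, the contribution of the kicks tends to zero in $L^1_{t,x}$ by (c). The nonlinear term is the convolution of an integrable kernel with a bounded sequence in $L^{3/2}_{t,x}$, so it is precompact. A subsequence thus converges in $L^1_{t,x}$, and hence in $L^2_{t,x}$. The limit is a weak solution with datum $u_0$ which satisfies (1).

Let $\mathcal B$ be the union of the sets $\bar t_j+\varrho^2\bigcap_k\mathcal B_k$ over the complete intervals. By (d) and parabolic regularity, the convergence is locally smooth away from $\mathcal B$. This gives (2) and (3). \qed

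\subsection{Proof of Theorem \ref{t:main0} and Corollary \ref{cor}}
Given a weak solution in $L^p_tL^q_x$, choose a time $t'\in(0,T)$ at which its weakly continuous representative lies in $L^q$. Since $q>3$, we can continue from $t'$ with a local mild solution, which is bounded in $L^q$ and smooth at a time $t''\in(t',T)$. On $[t'',T]$ we use Theorem \ref{t:main}, with $\varepsilon\le\frac2p+\frac2q-1$. Varying $u_1$ gives infinitely many solutions. Conversely, under \eqref{LS} the zero solution is unique by Proposition \ref{rigid}.

For the corollary take $u_0=0$ and $\|u_1\|_{L^\infty}=1$. Then $u\in L^{2a}_{t,x}$ with $a=\frac2{1+\varepsilon}$. Maximal regularity for the Stokes system gives $u\in L^a_tH^{1,a}_x$. By interpolation, $u\in L^r_tH^{s,r}_x$ with $r=\frac{2a}{1+s}$, and $\varepsilon$ is arbitrary. \qed

\section{Planar step: viscous vortices over long times}\label{s:conf}
The notation of this section and of the next is local to each. Consider the planar vorticity equation with viscosity $\nu$, for $t\ge1$. Let $g_t=(4\pi\nu t)^{-1}e^{-|x|^2/4\nu t}$ and $\omega(1)=2\pi\sum_j\gamma_jg_1(\cdot-z_j(1))$. The solution is global and smooth, and depends continuously on the points $z_j(1)$. We write $\omega=2\pi\sum\gamma_jf_j$, where
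\[
\partial_tf_j+u\cdot\nabla f_j=\nu\Delta f_j,\qquad f_j(1)=g_1(\cdot-z_j(1)),\qquad u=\sum_j\gamma_j\nabla^\perp\log|\cdot|*f_j.
\]
Let $z_j(t)=\int xf_j\dd x$.

The next lemma says that these centres almost solve the point vortex system. Results of this kind on a fixed time interval are in \cite{Ma,Gy}. We need a viscosity which is only polynomially small in the number of turnovers. The tail estimate below follows \cite{Ma,ISG}, and the use of the energy to keep vortices concentrated is inspired by \cite{Zb,Me}.

\begin{lem}\label{l:conf}
There is an absolute constant $A\ge20$ with the following property. Let $N\ge2$ and $\nu\le N^{-A}$. Suppose that there are at most $N$ vortices, that $1\le|\gamma_j|\le N$, and that $|z_i-z_j|\ge\sqrt t/N$ for $i\ne j$ and $1\le t\le T\le e^N$. Then, on $[1,T]$,
\[
\Big|\dot z_i-\sum_{j\ne i}\gamma_j\frac{(z_i-z_j)^\perp}{|z_i-z_j|^2}\Big|\le\sqrt{\nu/t},\qquad\int_{|x-z_i|>\nu^{1/7}\sqrt t}f_i\dd x\le\nu^{10}.
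\]
\end{lem}

\begin{proof}
Write $X\preceq Y$ for $X\le N^CY$ with $C$ absolute, and put $r_*=\nu^{1/7}\sqrt t$. By Lemma \ref{l:rearr}, $f_j\le(4\pi\nu t)^{-1}$. A part of $f_j$ with mass $\mu$ therefore induces a velocity $\preceq(\mu/\nu t)^{1/2}$. In particular $|u|\preceq(\nu t)^{-1/2}$, and hence $\int|x-z_j|^4f_j\preceq\nu^{-2}t^2$. We assume, and then improve, the bounds
\begin{equation}\label{boot}
I_j:=\int|x-z_j|^2f_j\le5\nu t,\qquad\int_{|x-z_j|>r_*}f_j\le\nu^{10}\qquad\text{for all }j.
\end{equation}

\emph{Step 1: the drift.} Fix $i$, and put $y=x-z_i$, $f=f_i$, $\gamma=\gamma_i$ and $\psi=\log|\cdot|*f$. Let $j\ne i$ and $|y|\le\sqrt t/2N$. By Taylor's formula, the part of $f_j$ within distance $r_*$ of $z_j$ induces the field of a point vortex, up to an error $\preceq\nu t^{-1/2}$ with gradient $\preceq\nu/t$. The rest of $f_j$ induces a velocity $\preceq\nu^4t^{-1/2}$. Since $\dot z_i=\int uf$ and $\int f\nabla^\perp\psi=0$, another Taylor expansion gives the first assertion, with an error $\preceq\nu t^{-1/2}$.

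Let $\phi$ be $\gamma^{-1}\sum_{j\ne i}\gamma_j\log|y+z_i-z_j|$ minus its first order Taylor polynomial at $y=0$, cut off smoothly between $|y|=\sqrt t/4N$ and $|y|=\sqrt t/2N$. In the variable $y$, the drift of $f$ is
\[
u-\dot z_i=\gamma\nabla^\perp(\psi+\phi)+b_1+b_2,
\]
where
\[
|\phi|+|y||\nabla\phi|+|y|^2|\nabla^2\phi|+t|\partial_t\phi|\preceq|y|^2/t,\qquad|b_1|+\sqrt t|\nabla b_1|\preceq\nu t^{-1/2}.
\]
Moreover $|b_2|\preceq\nu^4t^{-1/2}$ for $|y|\le r_*$, and $|b_2|\preceq(\nu t)^{-1/2}$ everywhere.

\emph{Step 2: the second moment.} The first part of the drift is orthogonal to $\nabla(\psi+\phi)$. Thus
\[
\frac{\dd}{\dd t}\int(\psi+2\phi)f=4\pi\nu\int f^2+2\int\big[\nabla(\psi+\phi)\cdot(b_1+b_2)+\nu\Delta\phi+\partial_t\phi\big]f.
\]
The first term is at most $\frac1{2t}$ by Lemma \ref{l:rearr}. Symmetrization gives $|2\int f\nabla\psi\cdot b_1|\le\|\nabla b_1\|_{L^\infty}$, so the second term is $\preceq\nu/t$.

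Let $\mathcal W(f)=\iint\log|y-y'|f(y)f(y')$. We have $\frac{\dd}{\dd t}\mathcal W(g_t)=\frac1{2t}$, $|\int\phi f|\preceq\nu$ and $\log T\le N$. With the notation of Lemma \ref{l:rearr}, it follows that
\[
\int_0^\infty\big(P_{g_t}(r)-P_f(r)\big)\frac{\dd r}r=\mathcal W(f)-\mathcal W(g_t)\preceq\nu.
\]
The integrand is nonnegative. We now split $I_i=\int_0^\infty r(1-P_f(r))\dd r$ at $r=2r_*$. The outer part is $\preceq\nu^4t$, by \eqref{boot}, the fourth moment bound and the Cauchy--Schwarz inequality. Hence $I_i-4\nu t\preceq r_*^2\nu+\nu^4t$, which improves the first bound in \eqref{boot}.

\emph{Step 3: the tail.} Let $r_k=e^{3k}\nu^{1/6}\sqrt t$ for $0\le k\le44$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $\chi_k=\chi(\log(|y|/r_k)+\phi)$ for $|y|\le r_*$, $\chi_k=1$ elsewhere, and $\mu_k=\int\chi_kf$. The derivatives of $\chi_k$ are supported in $r_k/2\le|y|\le3r_k$, and $\chi_{k-1}=1$ for $|y|\ge r_k/4$. Since $r_k$ increases with $t$,
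\[
\partial_t\chi_k+\nu\Delta\chi_k+(b_1+b_2)\cdot\nabla\chi_k\preceq\nu^{1/3}t^{-1}\chi_{k-1},\qquad\nabla^\perp(\log|y|+\phi)\cdot\nabla\chi_k=0.
\]
It remains to estimate $\int f\nabla^\perp(\psi-\log|y|)\cdot\nabla\chi_k$. Split $f$ at $|y|=r_k/4$. On the support of $\nabla\chi_k$, the inner part induces $\nabla^\perp\log|y|+O(I_ir_k^{-3})$. The outer part has mass at most $\min\{\mu_{k-1},16I_ir_k^{-2}\}$. By symmetrization, it contributes at most $\|\nabla^2\chi_k\|_{L^\infty}$ times the square of this mass. Both contributions are $\lesssim I_ir_k^{-4}\mu_{k-1}$.

We obtain $\dot\mu_k\preceq\nu^{1/3}t^{-1}\mu_{k-1}$. Since $\mu_k(1)\le e^{-c\nu^{-2/3}}$, induction gives $\mu_k\le\nu^{k/4}$ when $A$ is large. For $k=44$ this improves the second bound in \eqref{boot}.
\end{proof}

\section{Planar step: an expanding cluster without circulation}\label{s:cluster}
We identify $\R^2$ with $\mathbb C$, so that a vortex of strength $\gamma$ at the origin induces the velocity $i\gamma z/|z|^2$. The cluster consists of three concentric regular $m$-gons and $m$ small dipoles. The flow between the polygons holds an energy of order $m^2$, while doubling the size of the cluster uses an energy of order $m$. The dipoles shuttle between the polygons and carry the angular momentum needed for the expansion. A fast shuttling body plays a similar role in Xia's construction in celestial mechanics \cite{Xi}.

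\subsection{A dipole and one vortex}
Let $z_\pm$ have strengths $\pm1$, and let $z_0$ have strength $\gamma$, where $|\gamma|\in\{1000,2000\}$. Write
\[
z_+-z_-=ile,\quad|e|=1,\quad z_*=\tfrac12(z_++z_-),\quad l_\pm=|z_\pm-z_0|,\quad s=|z_0-z_*|.
\]
An isolated dipole has velocity $e/l$. Let $\vartheta$ be the angle from $e$ to $z_0-z_*$. The three-vortex system (see \cite{Ar}) conserves
\begin{equation}\label{inv}
\gamma z_0+ile,\qquad h_0=l\,(l_-/l_+)^\gamma,\qquad B=\frac{l^2+\gamma(l_-^2-l_+^2)}{h_0^2}=\frac{l^2+2\gamma ls\sin\vartheta}{h_0^2}.
\end{equation}

\begin{lem}\label{l:scatter}
There is $B_1>2$ such that the following holds for all large $R$. A motion which starts with $s=Rl$, $|\vartheta|<1$ and $B\in[2,B_1]$ returns transversally to $s=Rl$ within a time $O_R(h_0^2)$, with $\vartheta=\pi+O(1/R)$. Meanwhile $l\le h_0$ and all distances are $\gtrsim h_0$. The angle $\Theta$ through which $e$ turns satisfies $\Theta\sgn\gamma\ge30$ if $B=2$, and $|\Theta|\le1$ if $B=B_1$.
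\end{lem}

\begin{proof}
By reflection and scaling we may assume $\gamma>0$ and $h_0=1$. Put $q=l_+/l_-$. Initially $l=1+O(1/R)$, so $q<1$. Then \eqref{inv} gives
\[
l=q^\gamma,\qquad l_-^2=\frac{B-q^{2\gamma}}{\gamma(1-q^2)}\ge q^{2\gamma-2}.
\]
Hence $q<1$ persists and $l_-$ is the longest side of the triangle. The triangle inequality $l_-\le l+l_+$ reads
\[
\gamma(1+q)q^{2\gamma}-(B-q^{2\gamma})(1-q)\ge0.
\]
The left side has positive derivative and a single zero $q_*\in(0,1)$. We have $|\frac{\dd}{\dd t}l^2|=4\gamma\mathcal A(l_+^{-2}-l_-^{-2})$, where $\mathcal A$ is the area. By Heron's formula, $\mathcal A^2$ has a simple zero at $q_*$. So $q$ decreases to $q_*$ in finite time. The vortices are then collinear, and the later motion is the mirror image of the earlier one. Together with \eqref{inv}, this proves all claims except those on $\Theta$.

Next,
\[
\frac{\dd}{\dd t}(z_--z_0)=i\Big[(\gamma-1)\frac{z_--z_0}{l_-^2}+\frac{z_--z_+}{l^2}+\frac{z_+-z_0}{l_+^2}\Big].
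\]
The angles adjacent to the longest side are acute. Thus $z_--z_0$ rotates with angular velocity at least $(\gamma-1)l_-^{-2}$, and its total rotation differs from $\Theta$ by at most $\pi$. Let $B=2$. When $l_-\ge2$ we have $l^2\ge\frac12$ and $|\dot l_-|\le3$, and the vortices are not collinear. So $l_-$ spends a time at least $\frac13$ in $[2,3]$, and $\Theta\ge\frac{\gamma-1}{27}-\pi\ge30$.

For large $B$, the inequality $l_-(1-q)\le1$ gives $l_-\ge(B-1)/2\gamma$. Then $l=1+O(1/B)$, the relative velocity of the dipole is $e+O(1/B)$, and $|\dot e|\lesssim s^{-2}$. Count time from the collinear instant, when $e\perp z_0-z_*$. A continuity argument gives $s\gtrsim B+|t|$. Hence $\Theta=O(1/B)$.
\end{proof}

\subsection{The configuration}
Apply Lemma \ref{l:conf} with $N=m^{11}$ and $\nu=N^{-A}$ to the $5m$ vortices obtained from $z_1,z_2,z_3,z_+,z_-$ by rotations through multiples of $2\pi/m$. Their strengths are
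\[
\gamma_1=\gamma_3=\Gamma,\qquad\gamma_2=-2\Gamma,\qquad\gamma_\pm=\pm1,\qquad\Gamma=1000.
\]
The symmetry is preserved. Let $r_j,\theta_j$ be polar coordinates of $z_j$, with $\theta_j$ continuous in time. Put $\mu=\Gamma^2m/2$, $\kappa=3\Gamma^2+1$, and
\begin{equation}\label{xi}
\begin{gathered}
\rho=\sqrt{r_1r_3},\qquad\log\xi=-\mu\log\frac{r_3}{7r_1}-\kappa\log\rho,\qquad h=m^{-10}\xi\rho,\\
\Phi_1=\theta_1-\theta_2,\qquad\Phi_3=\theta_2-\theta_3.
\end{gathered}
\end{equation}
We use a small absolute constant $\vartheta_0$ and large constants $L$ and $R$. The symbol $o(1)$ denotes a quantity which is uniformly as small as we please if $L$, then $R$, then $m$ are taken large.

The data at $t=1$ depend continuously on a parameter $(a^1,a^2)\in[-1,1]^2$. We take $r_1=7^{-1/2}$, $r_3=7^{1/2}$, $\theta_2=\theta_3=0$ and $\theta_1=a^2/10$. Let $z_2'$ be the vortex of ring $2$ whose angle from $z_2$ is closest to $1/10$. The dipole has $l=m^{-10}$, and $e$ is the direction from $z_2'$ to $z_2$. Relative to $z_2$ it has $s=Rl$ and $\vartheta=\vartheta_0a^1$. Finally, $r_2$ is determined by
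\begin{equation}\label{angimp}
\Gamma(r_1^2-2r_2^2+r_3^2)+|z_+|^2-|z_-|^2=0.
\end{equation}

We work under the bounds
\begin{equation}\label{standing}
\tfrac14\le\xi\le4,\qquad|\log\rho|\le m^{2/3},\qquad m^{-1/2}\le t/\rho^2\le m^{1/2},
\end{equation}
which are improved in Section \ref{ss:itin}. Section \ref{ss:legs} will show that $l\lesssim h$ and that all distances are $\gtrsim h\gg\sqrt t/N$. By continuity, Lemma \ref{l:conf} then remains applicable. So the centres solve the point vortex system up to velocities $O(m^{-100}/\rho)$.

The left side of \eqref{angimp} is an invariant of that system, so it remains $O(m^{-99}\rho^2)$. By \eqref{xi} and \eqref{standing},
\[
r_j=\rho\,(\bar r_j+o(1)),\qquad(\bar r_1,\bar r_2,\bar r_3)=(1,5,7)/\sqrt7.
\]
Ring $j$ has stream function $\gamma_j\log|z^m-z_j^m|$. Up to exponentially small errors, the rings therefore make $z_j$ rotate with angular velocity
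\begin{equation}\label{Omega}
\Omega_1=\frac{\Gamma(m-1)}{2r_1^2},\qquad\Omega_2=\frac\Gamma{r_2^2},\qquad\Omega_3=-\frac{\Gamma(m+1)}{2r_3^2}.
\end{equation}

The energy $\frac1m\sum_{\rm pairs}\gamma\gamma'\log|z-z'|$ is conserved up to $o(1)$. Suppose that the dipole is at distance at least $Rl$ from the nearest ring vortex, and at distance $\gtrsim\rho/m$ from all other vortices. Then the energy equals
\[
\Gamma^2\big[\tfrac{m-1}2\log r_1-2\log r_2-\tfrac{m+1}2\log r_3\big]-\log l+3\Gamma^2\log m+o(1).
\]
Comparing with the initial time, we find at all such times
\begin{equation}\label{lh}
l=h\,(1+o(1)).
\end{equation}

\subsection{Encounters and flights}\label{ss:legs}
The dipole is to follow a prescribed sequence of \emph{legs}. A leg is a segment from one ring vortex, the source, to another, the target. Each leg used below has length comparable to $\rho$. It meets the circles $|z|=r_j$ only at its ends, and at angles at least $1/30$. The directions of consecutive legs differ by at least $1/2$.

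The motion is divided into steps of two kinds. At the end of each step we define a number $y^1$, and we continue only if $|y^1|\le1$.

\emph{Encounter.} This step starts with $s=Rl$, $|\vartheta|\le\vartheta_0$ and $B\in[2,B_1]$ relative to a ring vortex $z_0$. It ends when $s=Rl$ again. The other vortices induce velocities $O(m^2/\rho)=O(m^{-8}/h)$. After scaling by $h$, the motion is thus $C^1$-close to one from the compact family in Lemma \ref{l:scatter}. The final time is continuous in the parameter, by transversality. By \eqref{inv} and \eqref{lh}, $z_0$ is displaced by
\begin{equation}\label{push}
i\gamma^{-1}h\,(e_{\rm in}-e_{\rm out}+o(1)).
\end{equation}

Let $b\in(0,2\pi)$ be the angle from $e_{\rm in}$ to the direction of the next target, as seen from $z_*$ at the final time. It is continuous because consecutive legs have different directions. Put
\[
y^1=2\vartheta_0^{-1}(b-\Theta+4\pi\sgn\gamma).
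\]
If $|y^1|\le1$, then $\vartheta=\vartheta_0y^1/2$ relative to the next target. By Lemma \ref{l:scatter}, $y^1\sgn\gamma<-1$ if the step started with $B=2$, and $y^1\sgn\gamma>1$ if it started with $B=B_1$.

\emph{Flight.} Now $s,\vartheta,B$ refer to the target. The step starts with $|\vartheta|\le\vartheta_0/2$, and stops as soon as $s=Rl$ or $|\vartheta|=\vartheta_0$. Suppose that $z_+-z_-$ has so far changed by a relative amount less than $\vartheta_0$. Up to $O(m^2h)$, the dipole then lies in two cones of aperture $O(\vartheta_0)$ about the leg, with vertices at its ends. So all vortices other than the ends are at distance $\gtrsim\rho/m$ from it. If $s'$ is the distance to the nearer end,
\[
\dot z_*=\frac{e+O(1/R)}l,\qquad\Big|\frac{\dd}{\dd t}(z_+-z_-)\Big|\lesssim l\,(s'^{-2}+m^3\rho^{-2}).
\]
The distances to the two ends are monotone and change at speed $\gtrsim1/l$. Hence $\int s'^{-2}\dd t\lesssim1/R$. By continuity, $l$ and $e$ are constant up to a relative error $O(1/R)$ during the whole flight. For the same reason, the dipoles displace the ring vortices by only $o(h)$.

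The vector $z_0-z_*$ rotates with angular velocity $(\sin\vartheta+O(1/R))/(ls)$. So if $\vartheta=\pm\vartheta_0/2$ at the start, then $\pm\vartheta\ge\vartheta_0/4$ at the end. Also, $|\vartheta|$ can reach $\vartheta_0$ only at distance $\gtrsim\rho$ from the source, where this rotation dominates that of $e$. Both stopping conditions are therefore met transversally, and the final time is continuous in the parameter.

At the final time let $y^1$ be the affine function of $B$ which maps $[2,B_1]$ onto $[-1,1]$. We define $y^1$ in the same way at $t=1$. If $|\vartheta|\ge\vartheta_0/4$, then \eqref{inv} shows that $|B|\gtrsim R$, with the sign of $\gamma\vartheta$. Hence the two extreme starting values of $\vartheta$ send $y^1$ to opposite sides of $[-1,1]$. If $|y^1|\le1$, a new encounter begins. In that case $e$ is the direction of the leg up to $o(1)$, and a leg of length $\rho d$ has taken the time
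\begin{equation}\label{legtime}
h\rho\,(d+o(1)).
\end{equation}

In steps of both kinds, a ring which is not being visited rotates according to \eqref{Omega}, up to velocities $O(m^{-7}/\rho)$.

\subsection{The itinerary}\label{ss:itin}
A \emph{round trip} starts with an encounter at $z_2$, goes to another ring vortex, and ends with the flight back to $z_2$. The itinerary consists of cycles $k=0,\dots,\lfloor m^{3/2}\rfloor$, each made of four blocks. The positive absolute constants $c_1,c_2,g$ and the function $F$, with $F(0)=0$, are specified below.
\begin{itemize}
\item[(i)] An \emph{inner stroke}: $\lfloor c_1m^9\rfloor$ round trips to a fixed vortex of ring $1$, whose angle from $z_2$ is $\phi+O(1/m)$ modulo $2\pi$. Here $\phi=\Phi_1-F(2kL)$.
\item[(ii)] A \emph{wait}: $\lfloor c_2Le^{-g}m^9\rfloor$ round trips to $z_2'$.
\item[(iii)] An \emph{outer stroke}: $\lfloor c_1m^9\rfloor$ round trips to a fixed vortex of ring $3$, whose angle from $z_2$ is $-\phi+O(1/m)$ modulo $2\pi$. Here $\phi=\Phi_3-(2k+1)L$.
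\item[(iv)] A second \emph{wait}: $\lfloor c_2Lm^9\rfloor$ round trips to $z_2'$.
\end{itemize}
The labels of the targets do not depend on the parameter. Let $y^2$ be the value of $10\phi$ at the start of the most recent stroke. It is updated at the end of the last flight of each wait. We say that a parameter \emph{survives} as long as $|y^1|,|y^2|\le1$ after every step. We shall see that $|\phi|\le\frac15$ during a stroke, so the legs have the geometry required in Section \ref{ss:legs}. Below, $\triangle$ denotes an increment.

\emph{Strokes.} In a stroke with ring $j\in\{1,3\}$, the leg has length $\rho(d_j(\phi)+o(1))$, where $d_j(\phi)^2=\bar r_j^2+\bar r_2^2-2\bar r_j\bar r_2\cos\phi$. By \eqref{push}, one round trip changes $\log r_j$ by $\mp2h(d_j'(\phi)+o(1))/(\Gamma\bar r_j^2\rho)$, with the upper sign for $j=1$. With \eqref{xi}, \eqref{Omega} and \eqref{legtime}, this gives in both cases
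\[
\triangle\phi=\frac{\Gamma\xi}{m^9\bar r_j^2}(d_j(\phi)+o(1)),\qquad\triangle\log\xi=-\frac{\Gamma\xi}{m^9\bar r_j^2}(d_j'(\phi)+o(1)).
\]
Thus $\xi d_j(\phi)$ is constant up to $o(1)$ during the stroke.

Suppose that the stroke starts with $\frac12\le\xi\le2$ and $|\phi|\le\frac1{10}$. Fix $c_1$ so small that $\phi$ increases by less than $\frac1{10}$. The increase is also bounded below, and $\xi$ stays in $[\frac13,3]$. Since $d_j$ is even and increasing in $|\phi|$, there is $g\in(0,\frac1{10})$ such that
\begin{equation}\label{sweep}
\phi=\mp\tfrac1{10}\text{ at the start}\quad\Longrightarrow\quad\pm\triangle\log\xi\ge4g\text{ over the stroke.}
\end{equation}

\emph{Waits.} During a wait $\log r_1$ and $\log r_3$ change by $O(Lm^{-8})$, so $\xi$ changes by $o(1)$. By \eqref{Omega} and \eqref{legtime}, there is $c_2$ such that each round trip gives $\triangle\Phi_3=(\xi+o(1))/(c_2m^9)$. Hence $\Phi_3$ increases by $L(e^{-g}\xi+o(1))$ in block (ii), and by $L(\xi+o(1))$ in block (iv). In a stroke it increases by $O(1)$.

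We also need the ratio of the two phase increments to higher accuracy. By \eqref{push}, the mean angular velocity of $z_2$ over a waiting round trip is $\Omega_2+(\gamma_2^{-1}+o(1))r_2^{-2}$. So there is an absolute constant $c_3$ with
\begin{equation}\label{ratio}
\frac{\triangle\Phi_1}{\triangle\Phi_3}=\frac{r_3^2}{r_1^2}\exp\frac{c_3+o(1)}\mu=49\exp\frac{c_3-2\log\xi-2\kappa\log\rho+o(1)}\mu.
\end{equation}
In a stroke, and in the first round trip of a wait, the same formula holds with $O(1)$ in place of $o(1)$.

\emph{Slow variables.} Define
\[
F'(\Phi)=49\exp\Big[\frac1\mu\Big(c_3-g-\frac{\kappa g\Phi}{\mu L}\Big)\Big],\qquad\alpha=\log\rho-\frac{g\Phi_3}{2\mu L},\qquad P=\frac{\Phi_3-F^{-1}(\Phi_1)}L.
\]
On the relevant range $|\Phi|\le3Lm^{3/2}$ we have $F'=49+o(1)$. Initially $\alpha=0$, $P=o(1)$ and $\xi=1$. While $|\alpha|,|P|\le1$, formula \eqref{ratio} gives, for a waiting round trip,
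\begin{equation}\label{dP}
\mu\triangle P=\big(2\log\xi-g+2\kappa\alpha+o(1)\big)\,\triangle\Phi_3/L.
\end{equation}
The exceptional round trips of a cycle contribute $O(1/L)=o(1)$ to $\mu\triangle P$. In particular, $\alpha$ and $P$ vary by $O(1/m)$ during a cycle.

We claim that, for a surviving parameter, each cycle starts with
\begin{equation}\label{cycle}
\xi=1+P+o(1),\qquad(\alpha,P)\in E,
\end{equation}
where $E\subset\{|\alpha|\le\frac12,\ |P|\le\frac g{10}\}$ is a fixed ellipse. Assume this for cycle $k$. Let $\xi'$ and $\xi''$ be the values of $\xi$ in its two waits. At the start, $\Phi_3=(2k+P)L+O(1)$. So the outer stroke starts with
\begin{equation}\label{ph1}
\phi=L\,(e^{-g}\xi'-1+P+o(1)).
\end{equation}
If the parameter survives there, the next inner stroke starts with
\begin{equation}\label{ph2}
\phi=49L\,(\xi''-1-P+o(1)).
\end{equation}
Survival therefore forces $\xi'=e^g(1-P)+o(1)$ and $\xi''=1+P+o(1)$. This is the first part of \eqref{cycle}.

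By \eqref{xi}, the two strokes increase $\log r_1$ and $\log r_3$ respectively by $\mu^{-1}(\log(\xi'/\xi'')+o(1))$. The two waits increase $\Phi_3$ by $L(1-P+o(1))$ and $L(1+P+o(1))$. Using \eqref{dP}, we obtain over the whole cycle
\[
\mu\triangle\alpha=-2P+O(P^2)+o(1),\qquad\mu\triangle P=4\kappa\alpha-2gP+O(P^2)+o(1).
\]
The linear part has trace $-2g<0$ and determinant $8\kappa>0$. It has a positive definite quadratic strict Lyapunov function $V$. Take $E=\{V\le V_0\}$, with $V_0$ a small absolute constant. Then $V$ decreases over any cycle which starts in $\{V_0/2\le V\le V_0\}$. It changes by $O(1/m)$ over any cycle. Hence $E$ is invariant, and the claim follows.

Cycle $k$ thus has $\log\rho=gk/\mu+O(1)$ and lasts a time comparable to $L\rho^2/m$. So $t$ is comparable to $\rho^2$, with constants depending on $L$. This improves \eqref{standing}.

\emph{Choice of the parameter.} By \eqref{sweep} and \eqref{cycle}--\eqref{ph2}, if a stroke starts with $y^2=\mp1$, then the next one starts with $\pm y^2\gtrsim L$. Between updates $y^2$ is unchanged. The corresponding property of $y^1$ was checked in Section \ref{ss:legs}. By Lemma \ref{l:shoot}, some parameter survives to the end, when $\log\rho\gtrsim\sqrt m$. Until then the vortices stay concentrated in disjoint discs, by Lemma \ref{l:conf}. We rescale space by $\sqrt\nu$ and obtain the following result.

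\begin{prop}\label{p:long}
There are absolute constants $c,C>0$ such that, for large $m$, the planar vorticity equation with viscosity $1$ has a solution $\omega$ on $t\ge1$ with the following properties. The datum $\omega(1)$ is a sum of $5m$ translates of the heat kernel at time $1$, with coefficients and centres bounded by $m^C$. The solution is invariant under rotation by $2\pi/m$, it satisfies $\int\omega=\int|y|^2\omega=0$, and
\[
\|\omega(t)\|_{L^1}\ge1\qquad\text{for }1\le t\le e^{c\sqrt m}.
\]
\end{prop}

\subsection{Proof of Proposition \ref{p:profile}}
Write $X\preceq Y$ for $X\le m^CY$, where $C$ depends only on the number of derivatives. Let $\eta_0<1$ be a small absolute constant. An integrable planar vorticity with zero integral satisfies $\|\omega(t)\|_{L^1}\to0$ as $t\to\infty$ \cite[Theorem 1.2]{GW}. Apply the Navier--Stokes scaling so that $\|\omega(1)\|_{L^1}=\eta_0$, and let $\mathsf u$ be the velocity. By Proposition \ref{p:long}, the initial time becomes smaller than $e^{-c\sqrt m}\ll t_*$.

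As in Section \ref{s:conf}, $|\mathsf u|\preceq t^{-1/2}$. Parabolic smoothing gives $|\nabla^k\mathsf u|\preceq t^{-(k+1)/2}$ for $t\ge t_*/4$. For $N\ge1$,
\begin{equation}\label{mom}
(\partial_t+\mathsf u\cdot\nabla+\Delta)(t+|y|^2)^{N/2}\preceq t^{-1/2}(t+|y|^2)^{(N-1)/2}.
\end{equation}
Induction on $N$ gives $\mathcal N(t):=\int\ang{y/\sqrt t}^{100}|\omega|\dd y\preceq1$.

The moments of $\omega$ of order at most two vanish at all times, by symmetry and conservation. For $t\ge2$, Nash's inequality gives $|\mathsf u|\lesssim\eta_0t^{-1/2}$. Taylor expansion of the heat kernel and Duhamel's formula then yield, for $b\ge2$,
\[
\mathcal N(bt)\le(Cb^{-3/2}+C_b\eta_0)\,\mathcal N(t).
\]
We fix $b$, and then $\eta_0$, so that the factor is at most $1/b$. Hence $\mathcal N(t)\preceq\ang t^{-1}$. Interior estimates on parabolic cylinders of size $m^{-C}\sqrt t$ give
\[
|\partial_t^j\nabla^k\omega|\preceq t^{-1-j-k/2}\ang t^{-1}\ang{y/\sqrt t}^{-100},\qquad t\ge t_*/2.
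\]

A function with zero integral and $m$-fold symmetry is orthogonal to harmonic polynomials of degree less than $m$. By the multipole expansion, $\Delta^{-1}$ applied to such a function preserves bounds of this type, with a factor $t$ and a loss of at most four powers of $\ang{y/\sqrt t}$. We apply this to
\[
\psi=\Delta^{-1}\omega,\qquad\varphi=\Delta^{-1}\psi,\qquad\mathsf p=-\Delta^{-1}\div\div(\mathsf u\otimes\mathsf u),
\]
noting that $\int\psi=\frac14\int|y|^2\omega=0$. Put $\mathsf S=\nabla\nabla^\perp\varphi+(\nabla\nabla^\perp\varphi)^T$. Then $\div\mathsf S=\mathsf u$. We obtain \eqref{profile} for $\sqrt t\,\mathsf u$, $t\mathsf p$ and $\mathsf S$, with decay exponent $80$. The bound for $t\mathsf p$ contains the better factor $\ang t^{-2}$.

Let $\mathsf w$ solve \eqref{weq} with $\mathsf w(t_*/2)=0$. Then $\|\mathsf w\|_{L^1}\preceq\min\{t,1\}$. By \eqref{mom}, the same bound holds with the weight $\ang{y/\sqrt t}^{50}$. Interior estimates give \eqref{profile} for $\mathsf w$.

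The matrix $\int\mathsf u\otimes\mathsf u$ is isotropic by symmetry. For $\frac12\le t\le1$ we have $\|\omega\|_{L^1}\ge\eta_0$, and the spatial decay gives $\|\omega\|_{L^2}\ge m^{-C}$. Since $\|\omega\|_{L^2}^2\le\|\mathsf u\|_{L^2}\|\nabla\omega\|_{L^2}$, we conclude that $\mathcal E\ge m^{-C}$. \qed

\section{Iteration step: construction and estimates for the perturbation}\label{s:tubes}
Assume Proposition \ref{p:main} at level $n$, and let $v,\Sigma,S$ be given. By parabolic regularity, $|\nabla v|+|\nabla^2v|+|\partial_tv|\lesssim1$ on $[0,1]$.

\subsection{Lines and amplitudes}
Let $k$ range over the six directions $(e_i\pm e_j)/\sqrt2$, $i<j$. The matrices $k\otimes k$ form a basis of the symmetric matrices. So $X=\sum_ka_k(X)k\otimes k$ with $a_k$ linear and $a_k(\Id)=\frac12$. Fix $C_1$ such that $a_k(\Id+X)\in[\frac14,1]$ for $|X|\le1/C_1$.

Choose six disjoint closed geodesics of $\TT^3$ with these directions. Lift them to $\R^3$ and scale by $\lambda^{-1}$. This gives families $\LL_k$ of lines, each with length $\sqrt2\lambda^2$ per unit volume. The lines of $\LL=\bigcup\LL_k$ are at mutual distance $\gtrsim\lambda^{-1}$, and $d(x):=\dist(x,\LL)\lesssim\lambda^{-1}$.

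Let $S'$ be a mollification of $S$ at scale $\lambda^{-1/2}$. Let $\chi$ be a cut-off with bounded derivatives, equal to $1$ within distance $1$ of $\Sigma$ and supported within distance $2$. Put
\[
\sigma_0=\frac{C_1\delta}{\sqrt2\lambda^2\mathcal E},\qquad\sigma_k=\sigma_0\chi^4a_k\Big(\Id+\frac{S'}{C_1\delta}\Big),\qquad\beta=\lambda\sqrt{\sigma_0},\qquad t_0=t_*\sigma_0.
\]
Then $\beta^2\lesssim M\delta$ and
\begin{equation}\label{nash}
\sqrt2\lambda^2\mathcal E\sum_k\sigma_kk\otimes k=S'+C_1\delta\chi^4\Id.
\end{equation}
In the rest of this section $t_0\le t\le2\lambda\sigma_0$. Thus $\sqrt t\le\beta$, and $\beta$ is smaller than any fixed negative power of $\lambda$.

Let $\LL'$ be the part of $\LL$ within distance $3$ of $\Sigma$. Define
\begin{gather*}
h_t=(\sqrt t+d)^{-1/2},\qquad\Pi_t(x)=\int_{\LL'}K_t(x-x')\dd\mathcal H^1(x'),\\
\Omega_t=\{x:\dist(x,\LL\cap\supp\chi)\le M\sqrt t\}.
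\end{gather*}

\subsection{Constructing the perturbation}
Fix a line of $\LL_k$. Use orthonormal coordinates $(y,z)\in\R^2\times\R$ in which it is $\{y=0\}$, with the same frame for parallel lines. Let $\sigma(z)=\sigma_k(0,z)$. Let $c(z)$ be the component of $v|_{t=0,y=0}$ orthogonal to $k$, and put $\tilde y=y-tc(z)$. Where $\sigma>0$, define
\begin{gather*}
U=\sigma^{-1/2}\mathsf u,\qquad P=\sigma^{-1}\mathsf p,\qquad W=\frac{\sigma'}\sigma\mathsf w,\qquad\mathcal S=\mathsf S,\qquad\text{evaluated at }\Big(\frac t\sigma,\frac{\tilde y}{\sqrt\sigma}\Big),\\
Z=\int_0^\sigma\mathsf w\Big(\frac ta,\frac{\tilde y}{\sqrt a}\Big)\frac{\dd a}a,\qquad V=U+Wk.
\end{gather*}
Extend these functions by zero. They are well defined because $t/\sigma\ge t_*$. The field $U$ is transverse and divergence-free, and
\begin{equation}\label{divform}
U=\div\mathcal S,\qquad W=\div\big(Z(k+tc')\big).
\end{equation}

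Put $\Theta=\ang{y/\sqrt t}^{-7}\one_{\{\sigma(z)>0\}}$. By \eqref{profile}, a transverse derivative costs a factor $t^{-1/2}$. A derivative in $z$ costs a factor $\lambda/\chi(0,z)$ and one power of $\ang{y/\sqrt t}$. Also
\[
\ang{t/\sigma}^{-1}\le\min\{1,\ \chi^2\sqrt{\sigma_0/t},\ \chi^4\sigma_0/t\}.
\]
Hence $V$ is $C^2$ in space, and
\begin{equation}\label{tube}
\begin{gathered}
|U|\lesssim Mt^{-1/2}\ang{t/\sigma_0}^{-1}\Theta,\qquad|\mathcal S|+t|P|+t^{3/2}|\nabla_yP|+t\ang{y/\sqrt t}|\nabla_yV|\lesssim M\Theta,\\
|W|+\sqrt t|\partial_zV|\lesssim M\beta t^{-1/2}\Theta,\qquad|\partial_zW|+\sqrt t|\partial_z^2V|\lesssim M\beta^2t^{-1}\Theta,\\
|Z|\lesssim M\log(1+\sigma_0/t)\,\Theta\le M\min\{M,\sigma_0/t\}\,\Theta.
\end{gathered}
\end{equation}

Let $\bar U,\bar V,\bar\Theta$ be the sums of $U,V,\Theta$ over all lines. Since the lines are separated,
\begin{equation}\label{Theta}
\bar\Theta\lesssim\ang{d/\sqrt t}^{-7},\qquad\bar\Theta\lesssim t^{3/2}\Pi_t,\qquad\bar\Theta\lesssim M^{-4}\ang{d/\sqrt t}^{-3}\ \text{ outside }\Omega_t.
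\end{equation}
The approximate perturbation is
\[
\bar w=\zeta(t)\bar V,\qquad\zeta(t)=\min\{1,t/t_0-1\}.
\]

\subsection{Estimates for the perturbation}
Write $Q(w)=w\otimes w+v\otimes w+w\otimes v$.

\begin{prop}\label{p:approx}
For $t_0\le t\le2\lambda\sigma_0$,
\begin{equation}\label{approx}
\PP\bar w(t)=\int_{t_0}^t\KK_{t-s}\big(F+G-Q(\bar w)\big)\dd s,
\end{equation}
where $G$ is symmetric and vanishes for $t>2t_0$, and
\[
|G|\lesssim M^2t^{-1}\bar\Theta,\qquad|F|\lesssim\lambda^2\delta\,t^{-3/4}h_t,\qquad|\bar w-\PP\bar w|\lesssim\lambda^2\delta\,t^{-1/4}h_t.
\]
\end{prop}

\begin{proof}
Consider one line. The planar equations cancel the main transverse terms. Equation \eqref{weq} cancels the part of $\partial_zP$ which comes from $\sigma'$. What is left is
\begin{multline*}
\partial_tV-\Delta V+\div Q(V)+\nabla P\\
=-\partial_z^2V+\partial_z(WV)-t(c'\cdot\nabla_yP)k+\div\big((v-c)\otimes V+V\otimes v\big).
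\end{multline*}
The transverse part of $v-c$ is $O(|y|+t)$, and $\div V=\partial_zW$. By \eqref{tube}, the right side is $O(M^2\beta^2t^{-3/2}\Theta)$. It is also the divergence of a matrix of size $O(M^2\beta t^{-1}\Theta)$. Products of fields from different lines gain a factor $(\lambda\sqrt t)^7\le\beta^2$. So the residual $f$ of $\bar V$ satisfies
\[
|f|\lesssim M^2\beta^2t^{-3/2}\ang{d/\sqrt t}^{-7},\qquad f=\div F_0,\qquad|F_0|\lesssim M^2\beta t^{-1}\ang{d/\sqrt t}^{-7}.
\]

Let $\varphi$ be a radial mollifier supported in $|x|\le\lambda^{-1}$, and let $\kappa=\nabla\Delta^{-1}(\delta_0-\varphi)$, where $\delta_0$ is the Dirac mass. Then $|\kappa|\lesssim|x|^{-2}\one_{\{|x|\le1/\lambda\}}$. We have $f=\div F_1$ with $F_1=\kappa*f+\varphi*F_0$. By \eqref{k3} and $\sqrt t\le\beta$,
\[
|F_1|\lesssim M^2\beta^2t^{-1/2}h_t^2+M^2\beta\lambda^2\lesssim M^2\lambda\beta^2t^{-1/2}h_t^2.
\]
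Now we multiply by $\zeta$, use \eqref{divform} and apply $\PP$. This gives \eqref{approx} with
\[
G=\zeta'\sum_{\rm lines}(\mathcal S+Zk\otimes k)+(\zeta^2-\zeta)\bar V\otimes\bar V,\qquad F=\zeta F_1+t\zeta'\sum_{\rm lines}Zc'\otimes k.
\]
The bounds for $F$ and $G$ follow from \eqref{tube}, since $h_t\le t^{-1/4}$ and $M^2\lambda\beta^2\le\lambda^2\delta$.

Finally, $\bar V-\PP\bar V=(\kappa+\nabla\Delta^{-1}\varphi)*\sum\partial_zW$. In the second term we use \eqref{divform} to put two derivatives on the kernel, and $|\nabla^3\Delta^{-1}\varphi|\lesssim K_{\lambda^{-2}}$. By \eqref{tube} and \eqref{k3}, the result is $\lesssim M\beta^2h_t^2+M\sigma_0\lambda^3\lesssim M\beta^2h_t^2$.
\end{proof}

\section{Iteration step: estimates for the error}\label{s:track}
The flow $v+\bar w$ may be very unstable. We keep the solution close to it by cancelling, with kicks in $\Omega_t$, the stress through which the error could grow. Set
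\[
\theta(t)=\lambda^{10}\delta+M^{-1}(t_0/t)^{1/8}.
\]
Starting from $t_0$, let $\varrho_j$ be the largest power of $2$ with
\begin{equation}\label{steps}
2\varrho_j^2\le M^{-4}\delta\,t_j/\theta(t_j),
\end{equation}
and put $t_{j+1}=t_j+2\varrho_j^2$. Note that $|I_j|\le\lambda^{-10}t_j$. Stop at the first $t_J\ge\lambda\sigma_0$. These times depend only on $m$. Let $\Sigma_j$ be the union of the lattice cubes of side $\varrho_j$ which meet $\Omega_{t_{j+1}}$.

Take $u=\tilde u=v$ on $[-1,t_0]$. Then run the procedure of Section \ref{ss:concat} at level $n$, with
\[
w=\tilde u-v,\qquad H=\one_{\Omega_t}\big(Q(w)-Q(\bar w)+G\big).
\]
For $s\in I_j$, the set $\Sigma_j$ lies within distance $2M\sqrt s$ of $\LL\cap\supp\chi$. By \eqref{steps},
\begin{equation}\label{Dbound}
D(s)\lesssim M^4\theta s^{-1}\one_{\Sigma_j}\lesssim\min\big\{M^5\theta s^{-3/4}h_s,\ M^7\theta s^{1/2}\Pi_s\big\}.
\end{equation}

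\begin{prop}\label{p:track}
The procedure is well defined on $[t_0,t_J]$, and there
\begin{equation}\label{track}
|w-\bar w|\le\theta(t)\,t^{-1/4}h_t.
\end{equation}
\end{prop}

\begin{proof}
Let $E=w-\bar w$, and assume \eqref{track} at all times before $t$. Then $|\tilde u(s)|\lesssim Ms^{-1/2}$ for $s<t$, and
\[
|Q(w)-Q(\bar w)|\le(2|\bar w|+|E|+2|v|)|E|.
\]
Moreover $\theta\lesssim M^{-1}$ always, and $\theta\gtrsim M^{-1}$ on the support of $G$. By \eqref{tube}, \eqref{Theta} and Proposition \ref{p:approx},
\begin{equation}\label{Hbound}
|H|\lesssim M^3\theta s^{-3/4}h_s,\qquad\one_{\Omega_s^c}|Q(w)-Q(\bar w)+G|\lesssim M^{-1}\theta s^{-3/4}h_s.
\end{equation}
On each completed interval, \eqref{steps} now gives $|S_j|\lesssim M^{-1}\delta\one_{\Sigma_j}$ and $\varrho_j|\tilde u|\lesssim M\lambda^{-5}$. So \eqref{admiss} holds.

Subtracting \eqref{approx} and Duhamel's formula for $v$ from \eqref{duh}, we get
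\begin{multline*}
E(t)=\PP\bar w-\bar w-\int_{t_0}^t\KK_{t-s}\Big[F+\one_{\Omega_s^c}\big(Q(w)-Q(\bar w)+G\big)\Big]\dd s\\
+\Big(\mathcal J(t)-\int_{t_0}^t\KK_{t-s}H\dd s\Big).
\end{multline*}
By \eqref{k2},
\[
\int_{t_0}^t\Big(\frac t{t-s}\Big)^{1/4}\theta(s)s^{-3/4}K_{t-s}*h_s\dd s\lesssim\theta(t)t^{-1/4}h_t.
\]
Combining this with Proposition \ref{p:approx}, \eqref{J2}, \eqref{Dbound} and \eqref{Hbound}, we find
\[
|E(t)|\lesssim\big(\lambda^{-8}+M^{-1}+M^3\lambda^{-5/2}+M^{-6}M^5\big)\theta(t)t^{-1/4}h_t.
\]
For large $m$ this is \eqref{track} with a factor $\frac12$. The estimate uses only earlier times, so it also holds at the jump times. Between jumps, $E$ is continuous, and the smooth solution $\tilde u$ exists as long as it is bounded. Since $E(t_0)=0$, the proposition follows.
\end{proof}

\section{Verification of the iterative estimates at level $n+1$}\label{s:verify}
After $t_J$ there are no kicks. We first show that $u=\tilde u$ exists up to time $1$ and that
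\begin{equation}\label{wbound}
|w(t)|\le M^7\min\{t,\sigma_0\}\,\Pi_t,\qquad t_0\le t\le1.
\end{equation}
Define $\mathcal R$ by
\begin{equation}\label{split}
w(t)=-\int_{t_0}^{\min\{t,t_J\}}\KK_{t-s}(\zeta^2\bar U\otimes\bar U)\dd s+\mathcal R(t).
\end{equation}
By \eqref{k1}, a stress bounded by $g(s)s^{1/2}\Pi_s$ contributes to Duhamel's formula at most a multiple of
\begin{equation}\label{resp}
\Pi_t\int_{t_0}^t\Big(\frac t{t-s}\Big)^{1/2}g(s)\dd s.
\end{equation}
For $\zeta^2\bar U\otimes\bar U$ we can take $g=M^2\ang{s/\sigma_0}^{-2}$. So the first term of \eqref{split} is $\lesssim M^2\min\{t,\sigma_0\}\Pi_t$.

Assume \eqref{wbound} before time $t$. For $s\le t_J$, \eqref{tube} and \eqref{track} give $|w-\zeta\bar U|\lesssim(\theta+M\beta)s^{-1/2}$. Also $|\bar U|\lesssim Ms\Pi_s$. For $s>t_J$ we use $\Pi_s\lesssim s^{-3/2}+\lambda^2s^{-1/2}$. The jumps are controlled by \eqref{J1} and \eqref{Dbound}, and $|v|\le\lambda^{-1}$. Therefore $\mathcal R$ is bounded by a multiple of \eqref{resp}, with
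\[
g=M^7(\theta+M\beta)\one_{\{s\le t_J\}}+M^{14}\sigma_0^2\Big(\frac1{s^2}+\frac{\lambda^2}s\Big)\one_{\{s>t_J\}}+\frac{M^7\min\{s,\sigma_0\}}{\lambda\sqrt s}.
\]
The numbers $\theta(\sigma_0)$ and $\beta$ are smaller than any fixed negative power of $\lambda$, and $\lambda\sigma_0\le t_J\le2\lambda\sigma_0$. We obtain
\begin{equation}\label{Rem}
|\mathcal R(t)|\lesssim M^6t\,\Pi_t\quad(t\le\sigma_0),\qquad|\mathcal R(t)|\lesssim M^{14}\lambda^{-1}\sigma_0\Pi_t\quad(t\ge\sigma_0).
\end{equation}
This improves \eqref{wbound}. As in Proposition \ref{p:track}, the bound therefore holds on $[t_0,1]$.

\medskip
\emph{Proof of (a).} For $t\ge1$ put $w(t)=e^{(t-1)\Delta}w(1)$. Then \eqref{split} and \eqref{Rem} remain valid, and
\[
\sigma_0\Pi_t\lesssim\lambda^2\sigma_0\,K_t*\one_\Sigma\lesssim M\delta\,K_t*\one_\Sigma.
\]
For a single line, Proposition \ref{p:profile} gives
\[
\int_{t_0}^{t_J}\!\!\int_{\R^2}\zeta^2U\otimes U\dd y\dd s=\sigma(z)\,\mathcal E\,(\Id-k\otimes k)+O(M^2\sigma_0/\lambda).
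\]
In \eqref{split}, we discard the products of fields from different lines. For each line we then replace $\KK_{t-s}(x-(y,z))$ by $\KK_t(x-(0,z))$. The two kernels differ by $O((s+|y|)\ang y^4K_t(x-(0,z)))$. By \eqref{tube}, both operations cost $O(M^2\beta\sigma_0\Pi_t)$. Since $\KK_t$ annihilates multiples of the identity,
\[
w(t,x)=\mathcal E\sum_k\int_{\LL_k}\KK_t(x-x')\,\sigma_k(x')\,k\otimes k\dd\mathcal H^1(x')+O(M^{15}\lambda^{-1}\delta\,K_t*\one_\Sigma).
\]
Now $|\nabla\sigma_k|\lesssim\lambda^{1/2}\sigma_0$, and $\LL_k$ has period $\lambda^{-1}$. So we may replace $\dd\mathcal H^1$ by $\sqrt2\lambda^2\dd x'$, with an error $O(\lambda^{-1/2}\delta K_t*\one_\Sigma)$. By \eqref{nash}, the result is $\KK_tS'$. This differs from $\KK_tS$ by an error of the same size. The total error is $O(M^{-15}\delta K_t*\one_\Sigma)$, which proves (a) for large $m$.

\medskip
\emph{Proof of (b)--(d).} We have $|\Sigma_j|\lesssim M^2\lambda^2t_j|\Sigma|$. By \eqref{steps},
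\[
|\Sigma_j|\le N_j\varrho_j^2|\Sigma|,\qquad N_j=\lambda^3\theta(t_j)/\delta\ge1.
\]
Using \eqref{steps} again to count the intervals, we get
\begin{equation}\label{count}
\sum_jN_j\varrho_j^\varepsilon\lesssim\lambda^4\int_{t_0}^{t_J}\frac{\theta(t)^2}{\delta^2}\,t^{\varepsilon/2}\,\frac{\dd t}t\lesssim_\varepsilon\lambda^{24}\delta^{\varepsilon/2}+\lambda^4\delta^{-2}t_*^{\varepsilon/2}.
\end{equation}
The first term is the cost of keeping the tubes on course. The second is the cost of starting them, and it is here that the lifetime in Proposition \ref{p:long} is needed. By \eqref{param}, the sum in \eqref{count} is at most $\frac12$ for large $m$.

By \eqref{wbound}, $|w|\le C(m)K_1*\one_\Sigma$. Choose $C_m$, independent of $n$, so that $\|w\|_{L^p_tL^q_x}\le\frac12C_m|\Sigma|^{1/q}$ for all $p,q$. If $\frac2p+\frac2q\ge1+\varepsilon$, then \eqref{child} gives
\[
\|u-\tilde u\|_{L^p_tL^q_x}\le C_m|\Sigma|^{1/q}\sum_jN_j^{1/q}\varrho_j^{2/p+2/q-1}\le\tfrac12C_m|\Sigma|^{1/q}.
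\]
This proves (b). The defect is at most $2^{-n}\sum_j|\Sigma_j|\le2^{-n-1}|\Sigma|$, which is (c).

Finally, define $\mathcal B_{k+1}=\bigcup_j(\bar t_j+\varrho_j^2\mathcal B_k)$. These sets have the stated properties, by \eqref{count}. Property (d) follows from \eqref{wbound} outside $\mathcal B_1=[t_0,t_J]$, and from (d) at level $n$ on each $I_j$. The proof of Proposition \ref{p:main} is complete. \qed

\section{Appendix}
\subsection{Some technical tools}
\begin{lem}\label{l:rearr}
Let $f_j$ and $g_t$ be as in Section \ref{s:conf}, and put $P_f(r)=\iint_{|y-y'|\le r}f(y)f(y')\dd y\dd y'$. Then $f=f_j(t)$ satisfies
\[
f\le\frac1{4\pi\nu t},\qquad\int f^2\le\frac1{8\pi\nu t},\qquad P_f(r)\le P_{g_t}(r)\quad\text{for all }r>0.
\]
\end{lem}

\begin{proof}
We use the concentration comparison for the heat equation with a smooth, bounded, divergence-free drift \cite{GGL}. It states that $\int_Ef\le\int_Bg_t$ for every measurable set $E$, where $B$ is the centred disc with $|B|=|E|$. Hence no $L^r$ norm of $f$ exceeds that of $g_t$. Let $f^*$ be the symmetric decreasing rearrangement of $f$. Riesz's inequality gives $P_f\le P_{f^*}$. Convolutions of symmetric decreasing functions are symmetric decreasing, so two applications of the comparison give $P_{f^*}\le P_{g_t}$.
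\end{proof}

The next lemma is a standard form of topological shooting.

\begin{lem}\label{l:shoot}
Let $D_{-1}=[-1,1]^2$. For $0\le k\le n$, let $y_k:D_{k-1}\to\R^2$ be continuous, and put $D_k=y_k^{-1}([-1,1]^2)$. Let $y_{-1}$ be the identity. Suppose that for each $k\ge0$ and $i=1,2$ there is a sign $\iota$ such that $\pm\iota y_k^i\ge1$ on $D_{k-1}\cap\{y_{k-1}^i=\pm1\}$. Then $D_n\ne\emptyset$.
\end{lem}

\begin{proof}
After changing signs we may assume that every $\iota$ is $1$. Let $g_{-1}$ be the identity. We construct continuous maps $g_k:[-1,1]^2\to[-1,1]^2$ as follows. On $D_{k-1}$, let $g_k^i$ be the truncation of $y_k^i$ to $[-1,1]$. On $\{g_{k-1}^i=\pm1\}$, let $g_k^i=\pm1$. These prescriptions are compatible, and Tietze's theorem extends them. We have $g_n^i=\pm1$ on the corresponding sides of the square. By the Poincar\'e--Miranda theorem, $g_n$ has a zero. At this point $|g_k^i|<1$ for all $k$ and $i$. By induction on $k$, it lies in every $D_k$.
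\end{proof}

\begin{lem}
With the notation of Section \ref{s:tubes}, for $0<s<t$,
\begin{equation}\label{k1}
K_{t-s}*\Pi_s\lesssim\Big(\frac t{s(t-s)}\Big)^{1/2}\Pi_t,\qquad\Pi_t\lesssim t^{-3/2}+\lambda^2t^{-1/2}.
\end{equation}
If moreover $t\le\lambda^{-2}$, then
\begin{gather}
K_{t-s}*h_s\lesssim(t-s)^{-1/2}h_t,\label{k2}\\
\big(|x|^{-2}\one_{\{|x|\le1/\lambda\}}\big)*\ang{d/\sqrt t}^{-7}\lesssim th_t^2,\qquad K_{\lambda^{-2}}*\ang{d/\sqrt t}^{-7}\lesssim\lambda^3t.\label{k3}
\end{gather}
\end{lem}

\begin{proof}
The function $\sqrt tK_t$ is comparable to the Poisson kernel of $\R^3$ at height $\sqrt t$. The semigroup property gives the first bound in \eqref{k1}. The second holds because the length of $\LL$ in a ball of radius $r$ is $\lesssim r+\lambda^2r^3$.

The average of $d^{-1/2}$ over $B(x,r)$ is $\lesssim(\min\{r,\lambda^{-1}\}+d(x))^{-1/2}$. Since $h_s\le\min\{s^{-1/4},d^{-1/2}\}$, the average of $h_s$ over $B(x,r)$ is $\lesssim h_t(x)$ for $r\ge\sqrt{t-s}$. Summing over dyadic $r$ gives \eqref{k2}.

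Only boundedly many lines matter in the first bound of \eqref{k3}. Integration along each of them reduces it to the planar estimate $|y|^{-1}*\ang{y/\sqrt t}^{-7}\lesssim t/(\sqrt t+|y|)$. The second bound holds because $\ang{d/\sqrt t}^{-7}$ has average $O(\lambda^2t)$ over each period cell of $\LL$.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
By lowering $p$ we may assume that $\frac2p+\frac2q=1$. If $q=\infty$, then $u\in L^2_tL^\infty_x$, and $u$ is the smooth solution by the Ladyzhenskaya--Prodi--Serrin criterion for weak solutions \cite[Theorem 1.3]{CL}.

Let $4<q<\infty$. Weak solutions satisfy Duhamel's formula \cite{FJR}, so
\[
\|u(t)\|_{L^{q/2}}\lesssim\|u_0\|_{L^\infty}+\int_0^t(t-s)^{-1/2}\|u(s)\|_{L^q}^2\dd s.
\]
By the Hardy--Littlewood--Sobolev inequality, $u\in L^{p_1}_tL^{q_1}_x$ with $q_1=q/2$ and $\frac2{p_1}+\frac2{q_1}=1$. We repeat this until the spatial exponent is at most $4$. Interpolation then gives $u\in L^4_{t,x}$.

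In that case $\div(u\otimes u)\in L^2_tH^{-1}_x$. The linear theory of the Stokes system gives $u\in C_tL^2_x\cap L^2_tH^1_x$, and testing with $u$ gives the energy equality. So $u$ is a Leray--Hopf solution, and weak--strong uniqueness \cite{Se} applies. \qed

\end{document}
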